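\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\e}{\epsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\ty}{\tilde y}
\newcommand{\tz}{\tilde\zeta}
\newcommand{\claim}{\medskip\noindent{\bf Claim: }}

\begin{document}

\title{The local induction law for thin vortex tubes in the three-dimensional quasi-geostrophic equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
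\maketitle

\begin{abstract}
We prove the analogue of the vortex filament conjecture for the inviscid three-dimensional quasi-geostrophic equation. The initial potential vorticity fills, up to a small error, a tube of thickness $\e$ around a periodic graph $z\mapsto(X_0(z),z)$, with no further symmetry assumed. We show that on the time scale $1/|\log\e|$ the solution remains a thin tube whose axis obeys a quasilinear Schr\"odinger equation, the local induction law of the model. This holds for as long as the limit curve is smooth with slope less than $1/\sqrt2$. Above that slope the limit equation is linearly ill posed.
\end{abstract}

\section{Introduction}

Slow motions of a rapidly rotating, stably stratified fluid are described by the quasi-geostrophic equation. For constant stratification on $\R^2\times\T$, $\T=\R/\mathbb Z$, it reads
\begin{align}
\partial_tq+u\cdot\nabla q=0,\qquad u=-J\nabla\psi,\qquad \psi=G\ast q.\label{qg}
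\end{align}
Points are written $(x,z)$, the gradient $\nabla$ is always horizontal, and $J$ is the rotation by $\pi/2$. The kernel $G$ is the Green function of the full Laplacian $-\Delta_x-\partial_z^2$, normalized by $\int_\T G\,dz=-\frac1{2\pi}\log|x|$. Thus the potential vorticity $q$ moves within horizontal planes, and the planes interact through a three-dimensional Newtonian potential. Bounded $q$ produces a log-Lipschitz velocity, and Yudovich's argument \cite{Y}, \cite[Ch.~8]{MB} gives the following.

\begin{theorem}\label{classical}
For bounded, compactly supported initial data, (\ref{qg}) has a unique global bounded solution with compact support at each time. It is transported by the flow of $u$, which preserves area in each horizontal plane.
\end{theorem}

See \cite{BB} for the derivation of the model and for smooth solutions.

Suppose $q$ is concentrated within distance $\e$ of a curve $z\mapsto(X(z),z)$ and has unit circulation in every plane. Put
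\[
L=\log(1/\e),\qquad h(p)=(1+|p|^2)^{-1/2}\quad(p\in\R^2).
\]
The energy $\frac12\int q\psi$ is then $\frac L{4\pi}\int h(X')\,dz$ to leading order. In the time $\tau=Lt/4\pi$ this suggests the local induction law
\begin{align}
\partial_\tau X=J\partial_z\,Dh(\partial_zX)=-J\partial_z\Big(\frac{\partial_zX}{(1+|\partial_zX|^2)^{3/2}}\Big).\label{lia}
\end{align}
The eigenvalues of $D^2h(p)$ are $-h^3$ and $-(1-2|p|^2)h^5$. For slopes below $1/\sqrt2$, (\ref{lia}) is a quasilinear Hamiltonian Schr\"odinger equation; see \cite{FI} for the local theory of such equations. Around a line of slope $|p|>1/\sqrt2$ the mode $e^{ikz}$ grows at the rate $k^2h^4\sqrt{2|p|^2-1}$, so the linearized problem is ill posed. We claim no novelty for the formal law. As we recall, quasi-geostrophic filaments were already considered formally by Constantin \cite{C}, and the linear theory of long bending waves on columns in rotating stratified fluids is developed in \cite{Bi}.

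Our question is whether solutions of (\ref{qg}) which start as thin tubes stay thin and obey (\ref{lia}). For the Euler equations the corresponding question, with the binormal flow in place of (\ref{lia}), is the vortex filament conjecture. Rings are treated in \cite{BCM,GJZ} and helices in \cite{DDMW}. Jerrard and Seis \cite{JSe} treat general curves under the hypothesis that the vorticity remains concentrated. There are also results for viscous filaments \cite{FIV} and for the Gross--Pitaevskii equation \cite{JSm,DJMW}. For (\ref{qg}), rotating patches have been constructed \cite{GHM}, but we know of no rigorous derivation of a filament law, even for symmetric curves or under a concentration hypothesis. Here we derive (\ref{lia}) for all slopes below $1/\sqrt2$, with hypotheses on $q$ at time zero only.

In the plane, a concentrated vortex is controlled by its center and its moment of inertia, because the self-induced velocity changes neither \cite{MP}. In (\ref{qg}) neighboring planes exchange these moments, and the core turns about $\e^{-2}L^{-1}$ times while the curve moves a unit distance. We therefore combine the first and second moments of all horizontal sections with the energy. The result is a time-dependent Lyapunov functional in the spirit of Arnold \cite{A} and Wan and Pulvirenti \cite{WP}. Most of the paper is devoted to showing that it is coercive.

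A straight circular cylinder of slope $p$ has elliptical horizontal sections. They are described by the matrix
\[
A(p)=h(p)^{1/2}(I+p\otimes p)^{1/2},\qquad\det A(p)=1.
\]
Let $g_0$ be $1/\pi$ times the indicator function of the unit disc.

\begin{definition}
The tube of thickness $\e$ around a smooth curve $X:\T\to\R^2$ is
\[
q^\e[X](x,z)=\e^{-2}g_0\big(\e^{-1}A(X'(z))^{-1}(x-X(z))\big).
\]
Its mean velocity is $\bar u^\e[X](z)=\int u\,q^\e[X]\,dx$, where $u=-J\nabla G\ast q^\e[X]$.
\end{definition}

We make two assumptions throughout.

\medskip\noindent{\bf Assumption:} $X\in C^\infty([0,T]\times\T;\R^2)$ solves (\ref{lia}), $X_0=X(0,\cdot)$, and
\begin{align}
\max|\partial_zX|<p_*<1/\sqrt2.\label{slope}
\end{align}

\noindent{\bf Assumption:} The datum $q_0^\e$ has compact support, and
\begin{align}
0\le q_0^\e\le\frac1{\pi\e^2},\qquad\int_{\R^2}q_0^\e(x,z)\,dx=1\quad\text{for a.e. }z.\label{data}
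\end{align}

We measure the distance from $q_0^\e$ to a tube by its excess moment of inertia,
\begin{align}
\beta_\e=\e^{-3}\Big(\iint|A(X_0')^{-1}(x-X_0)|^2q_0^\e\,dx\,dz-\frac{\e^2}2\Big)\ge0.\label{beta}
\end{align}
For $q_0^\e=q^\e[X_0]$ one has $\beta_\e=0$. Mollifying $g_0$ at a scale $o(\e^{1/2})$ gives smooth data with $\beta_\e\to0$.

The law (\ref{lia}) is accurate only to order $1/L$, which is much larger than the thickness of the tube. So we first replace $X$ by a corrected curve. A corrected, nonlocal curve equation is also used in \cite{DJMW}.

\begin{lemma}\label{approx}
For small $\e$ there are curves $X^\e\in C^\infty([0,T]\times\T;\R^2)$ with the following properties.
\begin{itemize}
\item[(i)] $X^\e$ and each of its derivatives are bounded uniformly in $\e$, and $|\partial_zX^\e|\le p_*$.
\item[(ii)] $\sup_\tau\|X^\e-X\|_{H^1}\le C/L$ and $\|X^\e(0)-X_0\|_{C^1}\le C\e^4$.
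\item[(iii)] $\big|\partial_\tau^j\big(\frac L{4\pi}\partial_\tau X^\e-\bar u^\e[X^\e]\big)\big|\le C\e L$ for $j=0,1$.
\end{itemize}
\end{lemma}

Our main result is proved in Section \ref{conv}.

\begin{theorem}\label{main}
There are $\beta_0,\e_0,C>0$, depending only on $X$, with the following property. Let $\e\le\e_0$, let $q_0^\e$ satisfy (\ref{data}) with $\beta_\e\le\beta_0$, and let $q_\tau$ be the solution of (\ref{qg}) at time $t=4\pi\tau/L$. Then for every $\tau\in[0,T]$,
\begin{align}
\iint|x-X(\tau,z)|^2q_\tau\,dx\,dz&\le CL^{-2},\label{main1}\\
\iint|x-X^\e(\tau,z)|^2q_\tau\,dx\,dz&\le C(\e\beta_\e/L+\e^2L).\label{main2}
\end{align}
Moreover, there is a Lipschitz function $Z_\tau:\T\to\R^2$ such that
\begin{align}
\int_\T\big\|q_\tau(\cdot+Z_\tau(z),z)-q^\e[X^\e(\tau)](\cdot,z)\big\|_{L^1(\R^2)}^2dz\le C(\e\beta_\e+\e^2L^2).\label{main3}
\end{align}
\end{theorem}

The threshold in (\ref{slope}) enters twice. It makes the equation for $X^\e$ well posed, and by Lemma \ref{straight} it makes a straight tube energetically stable at every wavelength, including those comparable to the core. The condition $\beta_\e\le\beta_0$ asks for more than concentration near the curve, and we make no claim without it. Heuristically, $h$ is not globally concave, so a tilted tube can raise its energy by breaking into vertical segments. A small $\beta_\e$ leaves too little room for even one break.

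Section \ref{construction} proves Lemma \ref{approx}. Section \ref{deficit} describes densities whose energy is close to that of a vertical column. It relies on a quantitative Riesz inequality \cite{Ch,FL}. Section \ref{technical} extends these estimates to curved tubes. Constants $C,c>0$ may depend on $X$, and $\e$ is always taken small.

\section{Construction of the Approximate Filament}\label{construction}

\subsection{The Potential of a Tube}\label{core}

Let $\Lambda=1/\e$. We pass to \emph{core variables} by dividing lengths by $\e$ and time by $\e^2$, and multiplying $q$ by $\e^2$. The height becomes $\zeta=z/\e\in\T_\Lambda=\R/\Lambda\mathbb Z$, and (\ref{qg}) keeps its form with the kernel $G_\Lambda(x,s)=\e G(\e x,\e s)$.

Let $\Gamma(x,s)=\frac1{4\pi}(|x|^2+s^2)^{-1/2}$, so that $\nabla G_\Lambda=\sum_n\nabla\Gamma(x,s+n\Lambda)$. For $|s|\le\Lambda/2$ and $\varrho=|x|+|s|$,
\begin{equation}\label{green}
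\begin{gathered}
|G_\Lambda|\le C\varrho^{-1}+C\e(1+\e|x|),\qquad|\nabla^jG_\Lambda|\le C_j(\varrho^{-1}+\e)\varrho^{-j}\quad(j\ge1),\\
|\nabla^j(G_\Lambda-\Gamma)|\le C_j\e^{1+j}\quad(j\ge0,\ \varrho\le\Lambda).
\end{gathered}
\end{equation}
The vertical column is $f_*(y,\zeta)=g_0(y)$. Up to a constant its potential is $-w$, where
\[
w(y)=\frac{|y|^2-1}{4\pi}\quad(|y|\le1),\qquad w(y)=\frac{\log|y|}{2\pi}\quad(|y|\ge1).
\]

In this subsection $X$ is any smooth curve. Given an angle $\theta$, set
\[
\sA(z)=A(X'(z))e^{\theta J},\qquad\Phi(y,\zeta)=\big(\Lambda X(\e\zeta)+\sA(\e\zeta)y,\ \zeta\big).
\]
The map $\Phi$ preserves area in each plane and carries $f_*$ to the tube around $X$. In the coordinates $(y,\zeta)$ the kernel becomes
\[
K^X(y,\zeta;\ty,\tz)=G_\Lambda\big(\Phi(y,\zeta)-\Phi(\ty,\tz)\big).
\]
We write $s=\zeta-\tz$ and $d=|y-\ty|+|s|$, with $|s|\le\Lambda/2$ unless $s$ is integrated over $\R$. The horizontal part of $\Phi(y,\zeta)-\Phi(\ty,\tz)$ is
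\begin{align}
\Delta=sP+\sA(z)(y-\ty),\qquad P=\frac1{\e s}\int_{z-\e s}^z(X'+\e\sA'\ty),\qquad z=\e\zeta.\label{Delta}
\end{align}
If $P$ is bounded, then $|\Delta|+|s|$ is comparable to $d$. We also note that, uniformly in $y$,
\begin{equation}\label{ints}
\begin{gathered}
\int\frac{g_0(\ty)}{d}\,d\ty\le\frac C{1+|s|},\qquad
\int\frac{g_0(\ty)}{d^2}\,d\ty\le\frac{C\log(2+1/|s|)}{(1+|s|)^2},\\
\int\frac{g_0(\ty)}{d^3}\,d\ty\le\frac C{|s|(1+|s|)^2}.
\end{gathered}
\end{equation}

\begin{lemma}\label{potential}
Let $X$ and $\theta$ depend smoothly on $\tau$, and let $U=\iint K^Xf_*\,d\ty\,d\tz$. Then for all $y\in\R^2$,
\[
\nabla U=-h(X')\nabla w+R,\qquad|\partial_\tau^j\partial_z^kR|\le C_{jk}\,\e L,
\]
where $C_{jk}$ depends on bounds for finitely many derivatives of $X$ and $\theta$.
\end{lemma}

\begin{proof}
Summing over images gives $\nabla U=\sA^\top\int_\R\int\nabla\Gamma(\Delta,s)g_0(\ty)\,d\ty\,ds$. If $P$ is replaced by the constant $p=X'(z)$, this becomes the $y$-gradient of the potential of a straight tube. A horizontal vector $\sA y$ based on the axis of that tube ends at distance $h(p)^{1/2}|y|$ from the axis. So the tube is a circular cylinder of radius $h(p)^{1/2}$ and density $1/\pi$, and its potential is $-h(p)w(y)$ plus a constant.

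The difference $P-p$ and its $(\tau,z)$-derivatives are bounded by $C\min(1,\e(1+|s|))$. The $(\tau,z)$-derivatives of $\Delta$ are $O(d)$. By the mean value theorem and (\ref{ints}),
\[
|\partial_\tau^j\partial_z^kR|\le C\int_\R\int d^{-2}\min(1,\e(1+|s|))\,g_0(\ty)\,d\ty\,ds\le C\e L.\qedhere
\]
\end{proof}

\subsection{The Reduced Hamiltonian}

For the rest of this section we use the original variables. Let $V$ be the space of $\R^2$-valued trigonometric polynomials on $\T$ with mean zero and degree at most $\e^{-1/2}$. Let $\Pi$ be the $L^2$ projection onto $V$. For $p\in V$, let $\mathcal E(p)$ be the energy of the tube around a curve with derivative $p$. Let $F(p)\in V$ be the $L^2$ gradient of $4\pi\mathcal E/L$.

\begin{lemma}\label{reduced}
For $p\in V$ with $\|p\|_\infty\le p_*$ and for $v,v_i\in V$:
\begin{itemize}
\item[(a)] $\|D^lF(p)[v_1,\dots,v_l]\|_2\le C_l\|v_1\|_2\prod_{i\ge2}\|v_i\|_\infty$ for $l\ge1$.
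\item[(b)] $DF(p)$ is symmetric, and $-\langle DF(p)v,v\rangle\ge c\|v\|_2^2$.
\item[(c)] $\|\partial_z^2(F(p)-Dh(p))\|_2\le C/L$, where $C$ depends on a bound for $\|p\|_{H^3}$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $M_sv(z)=s^{-1}\int_{z-s}^zv$. Up to a constant, $8\pi\mathcal E(p)$ is the integral of
\[
\big(s^2+|sM_s\Theta+\e A(p)(y-\ty)|^2\big)^{-1/2}-\big(s^2+\e^2|y-\ty|^2\big)^{-1/2}
\]
over $z\in\T$ and $s\in\R$ and against $g_0(y)g_0(\ty)\,dy\,d\ty$. Here $\Theta=p+\e\partial_z(A(p))\ty$.

Say that a functional has \emph{size} $b$ if, for each $l\ge2$, its $l$-th variation is bounded by $C_lb\|v_1\|_2\|v_2\|_2\prod_{i\ge3}\|v_i\|_\infty$. The operator $M_s$ is a contraction on every $L^r$. Bernstein's inequality gives $\|\e v'\|_r\le C\e^{1/2}\|v\|_r$ on $V$, so $\Theta-p$ and all its variations carry a factor $\e^{1/2}$. Sizes can now be read off from the chain rule and H\"older's inequality.

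For $|s|\le\e$ the derivatives of the integrand in $(M_s\Theta,p)$ are bounded by $C(|s|+\e|y-\ty|)^{-1}$, so this range has size $1$. For $|s|\ge1$ the operator $sM_s$ is uniformly bounded on functions of mean zero. The size at fixed $s$ is then $|s|^{-3}$, so this range also has size $1$. For $\e<|s|<1$ the first term of the integrand is
\[
|s|^{-1}h\big(M_sp+M_s(\Theta-p)+\tfrac\e sA(p)(y-\ty)\big).
\]
Dropping the last two summands makes an error of size $|s|^{-1}(\e^{1/2}+\e/|s|)$, whose integral in $s$ is bounded. Hence
\[
\frac{4\pi}L\mathcal E(p)=\frac1{2L}\int_{\e<|s|<1}\int_\T h(M_sp)\,dz\,\frac{ds}{|s|}+\mathcal R(p),
\]
where $\mathcal R$ is translation invariant and has size $1/L$. The measure $ds/(2L|s|)$ on this range has mass one, and (a) follows.

For (b), use $-D^2h\ge c$ on $\{|p|\le p_*\}$ and $\|M_sv\|_2\ge\frac12\|v\|_2$ for $|s|\le c\e^{1/2}$. These values of $s$ carry at least a third of the measure.

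For (c), translation invariance shows that $\partial_z^2$ of the gradient of $\mathcal R$ is $O(1/L)$ in $L^2$. For the main term use $\|M_s^*Dh(M_sp)-Dh(p)\|_{H^2}\le C|s|$ and $\|\partial_z^2(1-\Pi)Dh(p)\|_2\le C\e^{1/2}$.
\end{proof}

\subsection{Path of the Filament}

\begin{proof}[Proof of Lemma \ref{approx}]
Let $p(\tau)\in V$ solve the ordinary differential equation
\begin{align}
\partial_\tau p=J\partial_z^2F(p),\qquad p(0)=\Pi X_0'.\label{ode}
\end{align}
Let $X^\e$ be the primitive of $p$ with the same mean as $X_0$, and write $\bar p=\partial_zX$. Fix $\gamma_0>0$ so small that $\|p-\bar p\|_{H^6}\le\gamma_0$ implies $\|p\|_\infty\le p_*$. We work on the largest interval $[0,T_\e]\subset[0,T]$ on which $\|p-\bar p\|_{H^6}\le\gamma_0$.

\claim All derivatives of $p$ are bounded on $[0,T_\e]$, uniformly in $\e$.

Give $\partial^\alpha=\partial_\tau^j\partial_z^k$ the weight $|\alpha|=2j+k$, and put $\cX_N=\sum_{|\alpha|\le N}\|\partial^\alpha p\|_2$. Since $F$ commutes with translations,
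\[
\partial^\alpha F(p)=DF(p)\partial^\alpha p+\mathcal R_\alpha,
\]
where $\mathcal R_\alpha$ is a sum of terms $D^lF(p)[\partial^{\alpha_1}p,\dots,\partial^{\alpha_l}p]$ with $l\ge2$, $\alpha_i\ne0$ and $\sum\alpha_i=\alpha$. We estimate such terms by Lemma \ref{reduced}(a), with the heaviest factor in $L^2$ and the others in $H^1\subset L^\infty$. Induction on $j$ in (\ref{ode}) gives $\cX_6\le C$ on $[0,T_\e]$, and $\cX_N(0)\le C_N$ for all $N$.

Let $N=2n\ge8$ and suppose that $\cX_{N-2}\le C$. For $|\alpha|=N$ we have $\|\mathcal R_\alpha\|_2\le C(1+\cX_{N-1})$. If also $k\ge2$, then (\ref{ode}) gives
\[
DF(p)\partial_\tau^j\partial_z^kp=-J\partial_\tau^{j+1}\partial_z^{k-2}p-\mathcal R_\alpha.
\]
Repeated use of Lemma \ref{reduced}(b) yields $\cX_N\le C(1+\|p_n\|_2+\cX_{N-1})$, where $p_n=\partial_\tau^np$. A derivative of odd weight contains a factor $\partial_z$, so integration by parts gives $\cX_{N-1}\le C(1+\cX_N^{1/2})$. Therefore $\cX_N\le C(1+\|p_n\|_2)$.

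The quantity $e_n=-\langle DF(p)p_n,p_n\rangle$ is comparable to $\|p_n\|_2^2$. Since $J\partial_z^2$ is skew,
\[
\dot e_n=-\langle D^2F(p)[p_1,p_n],p_n\rangle-2\langle DF(p)p_n,J\partial_z^2\mathcal R_{(n,0)}\rangle.
\]
Each term of $\partial_z^2\mathcal R_{(n,0)}$ has total weight $N+2$, and at least two of its factors carry a time derivative. Its heaviest factor thus has weight at most $N$, and the others have weight at most $N/2+1\le N-3$. Hence $|\dot e_n|\le C(1+e_n)$, and $\cX_N\le C$. The claim follows by induction.

\claim $\|p-\bar p\|_2\le C/L$ on $[0,T_\e]$.

By concavity, $e=\int h(\bar p)+Dh(\bar p)\cdot(p-\bar p)-h(p)\,dz$ is comparable to $\|p-\bar p\|_2^2$. Lemma \ref{reduced}(c) shows that $\partial_\tau(p-\bar p)=J\partial_z^2(Dh(p)-Dh(\bar p))+O(1/L)$ in $L^2$. By skewness again,
\[
\dot e=\int\partial_\tau\bar p\cdot\big[D^2h(\bar p)(p-\bar p)+Dh(\bar p)-Dh(p)\big]dz+O(e^{1/2}/L)\le C(e+L^{-2}).
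\]
Since $\Pi X_0'-X_0'$ is smaller than any power of $\e$, the claim follows.

\medskip
Interpolating between the two claims gives $\|p-\bar p\|_{H^6}\to0$. So $T_\e=T$ for small $\e$, and (i) and (ii) hold.

It remains to prove (iii). Apply Lemma \ref{potential} to $X^\e$ with $\theta=0$. Varying the curve in a direction $W\in V$ gives $D\mathcal E(p)[W']=\int(J\bar u^\e\cdot W+S\cdot W')\,dz$, where
\[
J\bar u^\e=\Lambda A^{-\top}\!\int\nabla U\,g_0\,dy,\qquad S\cdot v=\int\nabla U\cdot\big(A^{-1}DA[v]\,y\big)\,g_0\,dy,
\]
with $A$ and $DA$ evaluated at $p$. The radial part $-h\nabla w$ of $\nabla U$ contributes to neither integral. For the second one this is because $A^{-1}DA[v]$ has trace zero. Thus $\bar u^\e=O(L)$ and $S=O(\e L)$, together with all their derivatives.

Equation (\ref{ode}) now reads $\frac L{4\pi}\partial_\tau X^\e=\Pi(\bar u^\e+J\partial_zS)$. The function $\bar u^\e$ has mean zero because $\nabla G$ is odd. Therefore $\|(1-\Pi)\partial_\tau^j\bar u^\e\|_\infty\le C\e\|\partial_\tau^j\bar u^\e\|_{H^3}$, and (iii) follows.
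\end{proof}

\section{Estimates for the Energy Deficit}\label{deficit}

From now on we use core variables. Call $g$ on $\R^2$ \emph{admissible} if it has compact support, $0\le g\le1/\pi$ and $\int g=1$. Call a compactly supported $f$ on $\R^2\times\T_\Lambda$ admissible if almost every section $f_\zeta=f(\cdot,\zeta)$ is. For such $f$ put $E(f)=\frac12\int f\,G_\Lambda\ast f$, and define the energy deficit and the moments
\[
\cD=E(f_*)-E(f),\qquad\cM(\zeta)=\int yf\,dy,\qquad\cI=\iint|y|^2f\,dy\,d\zeta.
\]
Every section has second moment at least $1/2$, so $\cI\ge\Lambda/2$. The constants in this section are absolute.

\subsection{A Single Section}

Let $E_2(g)=-\frac1{4\pi}\iint\log|y-\ty|\,g(y)g(\ty)$ and $\cD_2(g)=E_2(g_0)-E_2(g)$. If $\int r=0$, write $\|r\|_{-1}^2=2E_2(r)=(2\pi)^{-2}\int|\hat r|^2|\xi|^{-2}d\xi$. Set $g_a=g_0(\cdot-a)$. For admissible $g$ the functions $g-g_a$ and $w(\cdot-a)$ have the same sign, so
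\begin{align}
\cA(g,a):=\int|w(y-a)|\,|g-g_a|\,dy=\cD_2(g)+\tfrac12\|g-g_a\|_{-1}^2.\label{Aid}
\end{align}
For small $t$ the set $\{|w|\le t\}$ is an annulus of width $O(t)$. Splitting the integral at $t=\cA^{1/2}$, and using $\|g-g_a\|_1\le2$ when $\cA$ is not small, we get
\begin{align}
\|g-g_a\|_1^2\le C\cA(g,a).\label{L1}
\end{align}

\begin{lemma}\label{order}
Let $0<\sigma\le5$ and $|r|\le1$. On $\R^2$ and on $\R^2\times\T_\Lambda$ respectively,
\[
\iint\log_+\frac\sigma{|y-\ty|}\,|r||\tilde r|\le C\sigma\int|w||r|,\qquad\iint_{d\le\sigma}\frac{|r||\tilde r|}d\le C\sigma\int|w||r|,
\]
where $\tilde r$ is the value of $r$ at the second point.
\end{lemma}

\begin{proof}
By symmetry we may restrict to $|w(\ty)|\le t:=|w(y)|$. It is enough to show that the integral of the kernel over these second points is at most $C\sigma t$. For small $t$ they lie on circles, respectively cylinders, whose radii fill an interval of length $O(t)$ near $1$. Each of these contributes $O(\sigma)$. For $t\ge c$ use that the full integral of the kernel is $O(\sigma^2)$.
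\end{proof}

\begin{lemma}\label{planar}
Every admissible $g$ satisfies $\min_a\cA(g,a)\le C\cD_2(g)$.
\end{lemma}

\begin{proof}
For $\rho>0$ let
\[
b(\rho)=\iint_{|y-\ty|<\rho}\big(g_0(y)g_0(\ty)-g(y)g(\ty)\big).
\]
Then $\cD_2(g)=\frac1{4\pi}\int_0^\infty b(\rho)\,d\rho/\rho$, and $b\ge0$ by the Riesz inequality and the bathtub principle. Theorem 1 of Frank and Lieb \cite{FL}, which extends a theorem of Christ \cite{Ch}, states in this setting that $b(\rho)\ge c\inf_a\|g-g_a\|_1^2$ for $\frac12\le\rho\le1$. So there is $a$ such that $r=g-g_a$ satisfies $\|r\|_1^2\le C\cD_2(g)$.

Write $-\log t=\log_+(\sigma/t)-\log\max(t,\sigma)$, and note that
\[
\big|\log\max(|y-\ty|,\sigma)\big|\le C_\sigma+C|w(y-a)|+C|w(\ty-a)|.
\]
With Lemma \ref{order} this gives $\frac12\|r\|_{-1}^2\le C(\sigma+\|r\|_1)\cA(g,a)+C_\sigma\|r\|_1^2$. If $\sigma$ and $\cD_2(g)$ are small, the first term can be absorbed in (\ref{Aid}) and the lemma follows.

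If instead $\cD_2(g)\ge c$, we average over $a$. Since $w-\frac1{2\pi}\log|y|$ is integrable, $\int\cA(g,a)g(a)\,da\le2\cD_2(g)+C\le C\cD_2(g)$.
\end{proof}

\subsection{The Axis of a Nearly Vertical Column}

For $Y:\T_\Lambda\to\R^2$ write $\delta Y=Y(\tz)-Y(\zeta)$, and define
\[
\cA_\zeta=\cA(f_\zeta,Y(\zeta)),\qquad\cN_\zeta=\int\frac{|\delta Y|^2}{s^2(1+|s|)}\,d\tz.
\]
Let $\cA$ and $\cN$ be the integrals of these quantities over $\zeta$.

\begin{theorem}\label{column}
There is $c_0>0$ such that the following holds. For admissible $f$ one has $\cD\ge0$, and if $\cD\le c_0$ there is a Lipschitz function $Y$ with
\[
\|Y'\|_\infty^2+\cA+\cN\le C\cD,\qquad\|Y\|_2^2+\|Y\|_\infty^2\le C\cI.
\]
\end{theorem}

\begin{proof}
The integral of $G_\Lambda$ in $s$ is the planar kernel plus a constant. Polarization therefore gives
\[
\cD=\int\cD_2(f_\zeta)\,d\zeta+\cB(f),\qquad
\cB(f)=\frac14\iint\big\langle f_\zeta-f_{\tz},\,G_\Lambda(\cdot,s)\ast(f_\zeta-f_{\tz})\big\rangle\,d\zeta\,d\tz.
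\]
The horizontal Fourier transform of $G_\Lambda(\cdot,s)$ is at least $e^{-|\xi||s|}/2|\xi|$. So $\cB$ is a nonnegative quadratic form, and $\cD\ge0$. We have $\cB(f)=\cB(f-f_*)$. On functions whose sections have mean zero, $\cB$ has the Fourier multiplier
\begin{align}
\frac12\Big(\frac1{|\xi|^2}-\frac1{|\xi|^2+k^2}\Big)=\frac{k^2}{2|\xi|^2(|\xi|^2+k^2)}.\label{mult}
\end{align}

Let $\|\cdot\|_\circ$ be the part of the norm $\|\cdot\|_{-1}$ which comes from $|\xi|\le1$. By (\ref{mult}), $\int\|f_{\zeta+s}-f_\zeta\|_\circ^2\,d\zeta\le C\cD$ for $|s|\le3$. Put $\omega(a)=\log(1+|a|^2)$. Both $\|g_a-g_b\|_\circ^2$ and $\|g_a-g_b\|_{-1}^2$ are comparable to $\omega(a-b)$, and $\omega(a+b)\le2\omega(a)+2\omega(b)$.

Choose measurably a minimizer $a(\zeta)$ of $\cA(f_\zeta,\cdot)$. Lemma \ref{planar} and (\ref{Aid}) give $\|f_\zeta-g_{a(\zeta)}\|_{-1}^2\le C\cD_2(f_\zeta)$. By the triangle inequality,
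\[
\int e(\zeta)\,d\zeta\le C\cD,\qquad\text{where } e(\zeta)=\int_{|s|\le3}\omega\big(a(\zeta)-a(\tz)\big)\,d\tz.
\]
Cut $\T_\Lambda$ into equal intervals of length between $1$ and $2$. Choose a point $\zeta_j$ in the left half of each one, so that $\sum e(\zeta_j)\le C\cD$. Averaging over intermediate points gives $\omega(a(\zeta_{j+1})-a(\zeta_j))\le C(e(\zeta_j)+e(\zeta_{j+1}))$. For small $c_0$ the left side is comparable to $|a(\zeta_{j+1})-a(\zeta_j)|^2$. Let $Y$ interpolate the values $a(\zeta_j)$ linearly. Then
\[
\|Y'\|_\infty^2+\|Y'\|_2^2+\int\omega(a-Y)\,d\zeta\le C\cD.
\]
By (\ref{Aid}), $\cA_\zeta\le C\cD_2(f_\zeta)+C\omega(a(\zeta)-Y(\zeta))$. Hence $\cA\le C\cD$.

Let $f_Y$ have sections $g_{Y(\zeta)}$. By (\ref{mult}) and (\ref{Aid}) we have $\cB(f-f_Y)\le\cA$, and so $\cB(f_Y)\le C\cD$. We may assume $|\delta Y|\le|s|$. For $|s|\ge1$ the frequencies $|\xi|\le1/|s|$ then contribute at least $c|\delta Y|^2|s|^{-3}$ to the integrand of $\cB(f_Y)$. The part of $\cN$ with $|s|\le1$ is at most $2\|Y'\|_2^2$. Thus $\cN\le C\cD$.

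Finally, the total mass of $f$ in $\{|y-Y|\ge2\}$ is at most $C\cA\le1/2$. Over any unit interval $I$, at least half of the mass therefore lies in $\{|y|\ge\sup_I|Y|-3\}$. Since each section has second moment at least $1/2$, this gives $\sup_I|Y|^2\le C\int_I\int|y|^2f$. The bounds on $Y$ follow.
\end{proof}

\section{Technical Expansion Lemmas}\label{technical}

In this section $K^X$ is the kernel of Subsection \ref{core} for the curve $X^\e(\tau)$ and the angle $\theta=-\Omega\tau$, where $\Omega$ is a constant. We treat three kernels $K$ together, each with a coefficient $\gamma(\zeta)$:
\[
(K,\gamma)=\big(K^X,h(\partial_zX^\e)\big),\qquad\big(\partial_\tau K^X,\partial_\tau h(\partial_zX^\e)\big),\qquad(G_\Lambda,1).
\]
Constants depend on $\Omega$ only in the second case.

Write $K[f_1,f_2]=\iint Kf_1\tilde f_2$ and $U_K=\iint Kf_*\,d\ty\,d\tz$, and let $\cF_K(\zeta)=\int\nabla U_K\,g_0\,dy$. By Lemma \ref{potential},
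\begin{align}
|\nabla U_K+\gamma\nabla w|+|\cF_K|\le C\e L.\label{UK}
\end{align}
The quantity to be estimated is the energy deficit with its linear part removed:
\[
\Xi_K=\tfrac12K[f_*,f_*]-\tfrac12K[f,f]+\int\cF_K\cdot\cM\,d\zeta.
\]
For $K=G_\Lambda$ it equals $\cD$. We also set
\[
\cP=\cD+\e^2L\,\cI,\qquad\cZ=\e^2L\,\cI+\e L^2.
\]

\begin{theorem}\label{coercive}
There are $\sigma,c,C>0$, independent of $\Omega$, such that for small $\e$ every admissible $f$ with $\cP\le\sigma^6$ satisfies
\[
c\cD-C\cZ\le\Xi_{K^X}\le C(\cD+\cZ),\qquad|\Xi_{\partial_\tau K^X}|\le C_\Omega(\cD+\cZ).
\]
\end{theorem}

Until the end of the proof $\sigma$ is a small parameter, $\cP\le\sigma^6$, and $\e$ is small depending on $\sigma$. We call a quantity \emph{negligible} if it is bounded by $C\sigma\cD+C_\sigma\cZ$ with $C$ independent of $\sigma$.

\subsection{Reduction to a Quadratic Form}

Take $Y$ from Theorem \ref{column}, so that $\|Y'\|_\infty+\e\|Y\|_\infty\le C\sigma^3$. Put
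\[
r(y,\zeta)=f(y+Y(\zeta),\zeta)-g_0(y).
\]
Let $O$ be the annulus $\{||y|-1|<\sigma\}$ and let $\bar r(\zeta)$ be the average of $r_\zeta$ over $O$. Set $r_1=(r-\bar r)\mathbf 1_O$ and $r_2=r-r_1$. All sections of $r$, $r_1$ and $r_2$ have mean zero, and $\|r_{1,\zeta}\|_1\le2\|r_\zeta\|_1$. Outside $O$ we have $|w|\ge c\sigma\log(2+|y|)$. Hence Theorem \ref{column} and (\ref{L1}) give
\begin{equation}\label{rb}
\begin{gathered}
\int\|r_\zeta\|_1^2\,d\zeta+\int|w||r_1|+\sigma\int\log(2+|y|)|r_2|\le C\cD\le C\sigma^6,\\
\int|y|^2|r|\le C\cI.
\end{gathered}
\end{equation}

As in \cite{Ch,FL}, we collapse $r_1$ radially onto the unit circle. For $|n|=1$ let
\[
\eta(n,\zeta)=\int_0^\infty r_1(\rho n,\zeta)\,\rho\,d\rho.
\]
We regard $\eta$ also as a measure on the cylinder $|y|=1$, and write $\|\eta_\zeta\|$ for its $L^2$ norm on the circle. In the variable $t=(\rho^2-1)/2$ we have $|w|\ge(1-C\sigma)|t|/2\pi$ on $O$. Since $|r|\le1/\pi$ and $r$ has the sign of $t$, the part of any ray in $O$ satisfies $\int|t||r|\,dt\ge\frac\pi2(\int r\,dt)^2$. Subtracting the mean can only decrease the $L^2$ norm, so
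\begin{align}
\mathcal S_\zeta:=\cA_\zeta-\tfrac14\|\eta_\zeta\|^2\ge-C\sigma\cA_\zeta.\label{slack}
\end{align}
With $\tilde\nabla$ denoting the gradient in $\ty$, define
\begin{align*}
Q_K(Y,\eta)={}&\frac14\int\gamma\|\eta_\zeta\|^2d\zeta-\frac12K[\eta,\eta]\\
&-(\delta Y\cdot\tilde\nabla K)[\eta,f_*]-\frac14\big((\delta Y\cdot\tilde\nabla)^2K\big)[f_*,f_*].
\end{align*}

\begin{lemma}\label{expansion}
The difference $\Xi_K-\int\gamma\mathcal S_\zeta\,d\zeta-Q_K(Y,\eta)$ is negligible.
\end{lemma}

\begin{proof}
We begin with bounds on the kernels. Let $\nabla_+=\nabla+\tilde\nabla$. The vectors $\Delta$ and $\partial_\tau\Delta$ are affine in $(y,\ty)$, and their $\nabla_+$ derivatives are $O(\e|s|)$. If $\e|\ty|\le1$, then (\ref{green}) and (\ref{Delta}) give
\begin{align}
|\nabla_{y,\ty}^j\nabla_+^iK|\le C\e^i(d^{-1}+\e)d^{-j},\qquad1\le i+j\le3.\label{Kb}
\end{align}
If also $\e|y|\le1$, then $\e\le C/d$ and (\ref{Kb}) holds for $i=j=0$ as well. For arbitrary pairs of points, (\ref{Delta}) with the two points exchanged gives $|\partial_\tau\Delta|\le C(1+\e|y|)(|\Delta|+|s|)$. Thus in all three cases
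\begin{align}
|K|\le C(1+\e|y|)\Big(\frac1{|\Delta|+|s|}+\e(1+\e|\ty|)\Big).\label{Kglobal}
\end{align}

For $0\le\vartheta\le1$ let $K_\vartheta=K(y+\vartheta Y(\zeta),\zeta;\ty+\vartheta Y(\tz),\tz)$. This shift changes $d$ by at most a factor of two, and
\[
\partial_\vartheta=Y(\zeta)\cdot\nabla_++\delta Y\cdot\tilde\nabla.
\]
In (\ref{Kb}), each $\vartheta$-derivative therefore costs a factor $\e|Y(\zeta)|+|\delta Y|/d\le C\sigma^3$. We expand
\[
\tfrac12K[f,f]=\tfrac12K_1[f_*,f_*]+K_1[r,f_*]+\tfrac12K_1[r,r]
\]
and treat the terms in turn. The sign $\simeq$ means equality up to a negligible error.

\claim $\e L\int|y||r|\simeq0$, and $\int\cF_K\cdot\cM\simeq\int\cF_K\cdot Y$.

By (\ref{rb}), the region $|y|\le2$ contributes at most $C\e L(\Lambda\cD)^{1/2}\le\sigma\cD+C_\sigma\e L^2$. For $|y|\ge2$ we have $\e L|y|\le\sigma w+C_\sigma\e^2L|y|^2$. Indeed, the left side tends to zero uniformly for $|y|\le\Lambda^{1/2}$, while $w\ge L/4\pi$ for larger $|y|$. This proves the first statement. The second follows from (\ref{UK}) and $\cM-Y=\int yr\,dy$.

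\claim $\frac12(K_1-K)[f_*,f_*]\simeq\int\cF_K\cdot Y+\frac14\big((\delta Y\cdot\tilde\nabla)^2K\big)[f_*,f_*]$.

Expand to second order in $\vartheta$. By the symmetry of $K$, the first-order term is $\int\cF_K\cdot Y$. The second-order terms containing $\nabla_+$, and the Taylor remainder, have integrands bounded by
\[
C\sigma|\delta Y|^2d^{-3}+C_\sigma\e^2|Y(\zeta)|^2d^{-1}.
\]
By (\ref{ints}) the integral is at most $C\sigma\cN+C_\sigma\e^2L\|Y\|_2^2$.

\claim $K_1[r,f_*]\simeq-\int\gamma\cA_\zeta\,d\zeta+(\delta Y\cdot\tilde\nabla K)[\eta,f_*]$.

The left side is $\int(U_K+W)r$, where $W=\iint(K_1-K)f_*\,d\ty\,d\tz$. Because sections have mean zero, only horizontal gradients of $U_K$ and $W$ matter. By (\ref{UK}) and the first claim, $\int U_Kr\simeq-\int\gamma\cA_\zeta\,d\zeta$. By (\ref{Kb}), $|\nabla W|\le C\sigma^3/(1+|y|)$ everywhere, so $\int Wr_2\simeq0$ by (\ref{rb}).

Let $W_0=\iint\delta Y\cdot\tilde\nabla K\,f_*\,d\ty\,d\tz$. For $|y|\le2$, Taylor's formula and (\ref{ints}) give
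\[
|\nabla W_0|\le C\sigma^3,\qquad|\nabla(W-W_0)|\le C\e|Y(\zeta)|+C\sigma^3\int\frac{|\delta Y|\,d\tz}{|s|(1+|s|)^2}.
\]
The last integral is at most $C\cN_\zeta^{1/2}$. Hence
\[
\Big|\int(W-W_0)r_1\Big|\le C\big(\e\|Y\|_2+\sigma^3\cN^{1/2}\big)\cD^{1/2}\simeq0.
\]
Also $|\int W_0(r_1-\eta)|\le C\sigma^3\int||y|-1||r_1|\le C\sigma^3\cD$. This proves the claim.

\claim $K_1[r,r]\simeq K[\eta,\eta]$.

Write $K_1[r,r]=K_1[r_1,r_1]+K_1[r_2,r+r_1]$ and apply (\ref{Kglobal}) to the last term. The Newtonian potential of $|r+r_1|$ is at most $C\sigma^2$, even after any area-preserving change of variables in the planes. Indeed, by (\ref{rb}) and the Cauchy--Schwarz inequality the range $|s|\ge1$ contributes $C\sigma^3$. The range $|s|\le1$ carries a bounded density of mass at most $C\sigma^3$, so it contributes $C(\sigma^3)^{2/3}$. Moreover $\e\int(1+\e|y|)|r+r_1|\le C\e(\Lambda^{1/2}+\e^2\cI)\le C\sigma^2$. Therefore
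\[
|K_1[r_2,r+r_1]|\le C\sigma^2\int(1+\e|y|)|r_2|\le C\sigma\cD+C\e^2\cI.
\]

On the support of $r_1\tilde r_1$ we have $|\nabla_{y,\ty}^j(K_1-K)|\le C\sigma^3d^{-1-j}$ for $j\le2$. For $|s|\le1$ apply Lemma \ref{order}. For $|s|\ge1$ both sections have mean zero, so their interaction is at most $C\sigma^3|s|^{-3}\|r_\zeta\|_1\|r_{\tz}\|_1$. It follows that $K_1[r_1,r_1]\simeq K[r_1,r_1]$.

Finally, use a Lipschitz cutoff in $d/\sigma$ to split $K=K^{\rm near}+K^{\rm far}$, with supports in $\{d\le\sigma\}$ and $\{d\ge\sigma/2\}$. By Lemma \ref{order}, $K^{\rm near}[r_1,r_1]=O(\sigma\cD)$. By Schur's test and (\ref{slack}), $K^{\rm near}[\eta,\eta]=O(\sigma\cD)$. We have $|\nabla K^{\rm far}|\le C\min(\sigma^{-2},s^{-2})$. By (\ref{rb}), the potential it produces from $r_1+\eta$ has gradient $O(\sigma)$ on $|y|\le2$. Thus
\[
|K^{\rm far}[r_1-\eta,r_1+\eta]|\le C\sigma\int||y|-1||r_1|\le C\sigma\cD.
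\]
This proves the last claim. The four claims together give the lemma.
\end{proof}

\subsection{The Straight Tube}

For $p\in\R^2$ let $Q^p$ be the form $Q_K$ on $\R^2\times\R$ with
\[
K=\Gamma^p:=\Gamma\big(sp+A(p)(y-\ty),s\big),\qquad\gamma=h(p).
\]
The Bessel multipliers below are those of a self-gravitating cylinder \cite{CF}. The axisymmetric one has the wrong sign at long wavelengths. The point of the lemma is that the constraint on horizontal sections overcomes this when $2|p|^2<1$.

\begin{lemma}\label{straight}
Let $|p|\le p_*$. Let $Y$ be Lipschitz and let $\eta\in L^2$ have sections of mean zero, both with compact support. Then $Q^p(Y,\eta)\ge c\,Q^0(Y,\eta)\ge0$, where $c>0$ depends only on $p_*$.
\end{lemma}

\begin{proof}
Write $h=h(p)$ and $\eta_Y=Y\cdot n/\pi$. The proof of Lemma \ref{potential} shows that $\iint\tilde\nabla\Gamma^pf_*\,d\ty\,d\tz=hn/2\pi$ at $y=n$. Integrating by parts in the discs and using $\tilde\nabla\Gamma^p=-\nabla\Gamma^p$, we obtain
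\begin{align*}
(\delta Y\cdot\tilde\nabla\Gamma^p)[\eta,f_*]&=\Gamma^p[\eta,\eta_Y]-\tfrac h2\langle\eta,\eta_Y\rangle,\\
\big((\delta Y\cdot\tilde\nabla)^2\Gamma^p\big)[f_*,f_*]&=2\Gamma^p[\eta_Y,\eta_Y]-h\|\eta_Y\|_2^2.
\end{align*}
Hence $Q^p=\frac h4\|\mu\|_2^2-\frac12\Gamma^p[\mu,\mu]$, where $\mu=\eta+\eta_Y$ has sections of mean zero.

The Fourier transform of $\Gamma^p$ in $(y-\ty,s)$ is
\[
\frac1{|A^{-1}\xi|^2+(k-\xi\cdot A^{-1}p)^2}=\frac h{|\xi-\kappa p|^2+\kappa^2},\qquad\kappa=h^{3/2}k.
\]
Its transform in $s$ alone is therefore $\frac h{2\pi}e^{i\kappa p\cdot(y-\ty)}\mathrm K_0(|\kappa||y-\ty|)$. Let $\hat\mu(n,k)$ be the unitary Fourier transform of $\mu$ in $\zeta$. Put $\varphi=e^{-i\kappa p\cdot n}\hat\mu$, and let $\varphi_m$ be its coefficients in the orthonormal Fourier basis of the circle. The addition formula for $\mathrm K_0$ gives
\[
Q^p=\frac h4\int\sum_{m\in\mathbb Z}\lambda_{|m|}(\kappa)|\varphi_m|^2\,dk,\qquad\lambda_m(\kappa)=1-2\,\mathrm I_m(|\kappa|)\mathrm K_m(|\kappa|).
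\]

We use three classical formulas \cite{W}:
\[
\mathrm I_m\mathrm K_m(|\kappa|)=\int_0^\infty\frac{t\,\mathrm J_m(t)^2}{t^2+\kappa^2}\,dt=\int_0^\infty e^{-\kappa^2t-\frac1{2t}}\,\mathrm I_m\Big(\frac1{2t}\Big)\frac{dt}{2t},
\]
and $\int_0^\infty\mathrm J_m^2\,dt/t=1/2m$ for $m\ge1$. Since $\mathrm I_m$ decreases in $m$, they give $\lambda_m\ge\max(\lambda_1,\frac12)$ for $m\ge2$. They also give
\begin{align}
\lambda_1=2\kappa^2\int_0^\infty\frac{\mathrm J_1(t)^2}{t(t^2+\kappa^2)}\,dt\ge c\min(1,\kappa^2).\label{lambda1}
\end{align}
Now $(t\mathrm J_0\mathrm J_1)'=t(\mathrm J_0^2-\mathrm J_1^2)$ and $(t^2\mathrm J_1^2)'=2t^2\mathrm J_0\mathrm J_1$. Two integrations by parts yield
\[
\lambda_1-\lambda_0=8\int_0^\infty\frac{t^3\,\mathrm J_1(t)^2}{(t^2+\kappa^2)^3}\,dt\le\frac{4\lambda_1}{\kappa^2}.
\]
On the other hand $\hat\mu$ has mean zero on the circle, so
\[
|\varphi_0|^2=\frac1{2\pi}\Big|\oint(e^{-i\kappa p\cdot n}-1)\hat\mu\Big|^2\le\frac{\kappa^2|p|^2}2\|\varphi\|^2.
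\]
Combining the last two inequalities,
\begin{align}
\sum_m\lambda_{|m|}|\varphi_m|^2&\ge(1-2|p|^2)\lambda_1\|\varphi\|^2+\sum_{|m|\ge2}(\lambda_{|m|}-\lambda_1)|\varphi_m|^2\notag\\
&\ge c\Big(\lambda_1(\kappa)\|\varphi\|^2+\sum_{|m|\ge2}|\varphi_m|^2\Big).\label{gap}
\end{align}

The corresponding sum for $Q^0$ is nonnegative and at most $\lambda_1(k)\|\hat\mu\|^2+\sum_{|m|\ge2}|\hat\mu_m|^2$. By (\ref{lambda1}), $\lambda_1(k)\le h^{-3}\lambda_1(\kappa)$ and $\|\hat\mu-\varphi\|^2\le C\lambda_1(\kappa)\|\varphi\|^2$. So this sum is bounded by a multiple of the right side of (\ref{gap}).
\end{proof}

\subsection{Freezing the Slope}

Choose smooth functions $\chi_j$ on $\T_\Lambda$ with $\sum\chi_j^2=1$ and $\sum|\chi_j'|^2\le C_\sigma\e^2$, each supported in an interval of length $\sigma\Lambda$. Let $p_j$ be the value of $\partial_zX^\e$ at a point of the $j$-th interval. We may regard $(\chi_jY,\chi_j\eta)$ as defined on the line.

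\begin{lemma}\label{freeze}
In all three cases $|Q_K(Y,\eta)|\le C\cD$. If $\theta=0$, then
\[
Q_{K^X}(Y,\eta)-\sum_jQ^{p_j}(\chi_jY,\chi_j\eta)\qquad\text{and}\qquad Q_{G_\Lambda}(Y,\eta)-\sum_jQ^0(\chi_jY,\chi_j\eta)
\]
are negligible.
\end{lemma}

\begin{proof}
The last three terms of $Q_K$ are the integral over $(\zeta,\tz)$ of a quadratic form in the triple $v=(\eta_\zeta,\eta_{\tz},\delta Y)$. Suppose that $|\nabla_{y,\ty}^lK|\le bd^{-1-l}$ for $l\le2$ and $|y|,|\ty|\le1$. Then this form is bounded by $Cb|v|_s^2$, where
\[
|v|_s^2=\frac{\log(2+1/|s|)}{(1+|s|)^3}\big(\|\eta_\zeta\|^2+\|\eta_{\tz}\|^2\big)+\frac{|\delta Y|^2}{s^2(1+|s|)}.
\]
For $K[\eta,\eta]$ this follows from Schur's test when $|s|\le1$, and from the vanishing of both means when $|s|\ge1$. For the other two terms it follows from the vanishing mean of $\eta_\zeta$ and the last bound in (\ref{ints}). By Theorem \ref{column} and (\ref{slack}), $\iint|v|_s^2\le C\cD$. This proves the first statement.

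The triple belonging to $(\chi_jY,\chi_j\eta)$ is
\[
v_j=\chi_j(\zeta)v+v_j',\qquad v_j'=\big(\chi_j(\tz)-\chi_j(\zeta)\big)\big(0,\eta_{\tz},Y(\tz)\big).
\]
Since $\sum_j|\chi_j(\tz)-\chi_j(\zeta)|^2\le C_\sigma\e^2s^2$,
\[
\sum_j\iint|v_j'|_s^2\le C_\sigma\e^2L\big(\|\eta\|_2^2+\|Y\|_2^2\big)\le C_\sigma\cZ.
\]
By the Cauchy--Schwarz inequality, $Q_K(Y,\eta)-\sum_jQ_K(\chi_jY,\chi_j\eta)$ is negligible, and $\sum_j\iint|v_j|_s^2\le C\cD+C_\sigma\cZ$.

It remains to replace $K^X$ by $\Gamma^{p_j}$ in the $j$-th term. On the torus and on the line, the pairs with $|s|\ge\sigma\Lambda$ contribute at most $C_\sigma\e^2(\|\eta\|_2^2+\|Y\|_2^2)$ in total. For the other pairs with $v_j\ne0$, both $P-p_j$ and $\sA-A(p_j)$ are $O(\sigma)$, and $\e d\le C\sigma$. By (\ref{green}) the bound above then applies to $K^X-\Gamma^{p_j}$ with $b=C\sigma$. Also $|\gamma-h(p_j)|\le C\sigma$ on the support of $\chi_j$. The replacement therefore has a negligible effect. The same argument for the zero curve treats $G_\Lambda$.
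\end{proof}

\begin{proof}[Proof of Theorem \ref{coercive}]
Both upper bounds follow from Lemma \ref{expansion} and the first statement of Lemma \ref{freeze}. For the lower bound we may assume $\theta=0$, because rotating all sections of $f$ through one angle changes neither $\cD$ nor $\cI$. Let $c\le\frac12$ be as in Lemma \ref{straight}, and note that $h(\partial_zX^\e)\ge\frac12$. By (\ref{slack}) and Lemmas \ref{expansion}--\ref{freeze}, up to negligible errors,
\[
\Xi_{K^X}\ge c\Big(\int\mathcal S_\zeta\,d\zeta+\sum_jQ^0(\chi_jY,\chi_j\eta)\Big)=c\,\Xi_{G_\Lambda}=c\cD.
\]
That is, $\Xi_{K^X}\ge(c-C\sigma)\cD-C_\sigma\cZ$. Now fix $\sigma$ small.
\end{proof}

\section{Convergence to the Filament}\label{conv}

We now prove Theorem \ref{main}.

\subsection{The Equation in the Frame of the Tube}

Let $\Phi_\tau$ be built from $X^\e(\tau)$ and $\theta=-\Omega\tau$. Let $f(\tau)$ be the solution $q_\tau$, written in core variables and composed with $\Phi_\tau$. By Theorem \ref{classical} and (\ref{data}), $f(\tau)$ is admissible and $\cP$ is continuous in $\tau$.

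Put $\nu=\e^2L/4\pi$, the derivative of $\tau$ with respect to core time. Differentiate $x=\Lambda X^\e+\sA y$ along a trajectory and use $\sA^\top J\sA=J$. This shows that the particles of $f$ move by
\begin{align}
\nu\frac{dy}{d\tau}=-J\nabla\Big(\iint K^Xf\,d\ty\,d\tz+\phi\Big),\qquad\phi=\ell\cdot y+\tfrac12\,y\cdot By,\label{frame}
\end{align}
where
\[
\ell=-\nu\Lambda\,\sA^\top J\,\partial_\tau X^\e,\qquad B=-\nu\,\sA^\top J\,\partial_\tau\sA.
\]
The matrix $B$ is symmetric, and the rotation in $\sA$ contributes $-\nu\Omega I$ to it. Write $\cF=\cF_{K^X}$, so that $\cF=\e\sA^\top J\bar u^\e[X^\e]$. Then
\[
\cF+\ell=\e\sA^\top J\Big(\bar u^\e[X^\e]-\frac L{4\pi}\partial_\tau X^\e\Big).
\]
Lemma \ref{approx} therefore gives
\begin{align}
|\cF+\ell|+|B+\nu\Omega I|\le C\nu,\qquad|\partial_\tau(\cF+\ell)|+|\partial_\tau B|\le C_\Omega\nu,\label{small}
\end{align}
with $C$ independent of $\Omega$.

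The Hamiltonian of (\ref{frame}) is $H_\tau(f)=\frac12K^X[f,f]+\int\phi f$. Our Lyapunov functional is
\begin{align}
\mathcal L(\tau)&=H_\tau(f_*)-H_\tau(f(\tau))\notag\\
&=\Xi_{K^X}-\int(\cF+\ell)\cdot\cM\,d\zeta-\frac12\int y\cdot By\,(f-f_*).\label{lyap}
\end{align}

\subsection{The Lyapunov Estimate}

Let $\sigma$ be as in Theorem \ref{coercive}. The first two claims hold at all times when $\cP\le\sigma^6$. In both we use $\int|\cM|\,d\zeta\le(\Lambda\cI)^{1/2}\le2\cI$.

\claim For a suitable $\Omega$,
\begin{align}
c\cP-C\e L^2\le\mathcal L\le C(\cP+\e L^2).\label{equiv}
\end{align}

By Theorem \ref{coercive}, (\ref{small}) and (\ref{lyap}),
\[
\mathcal L\ge c\cD+\big(\tfrac12\Omega-C_1\big)\nu\cI-C_\Omega\e L^2,
\]
where $C_1$ does not depend on $\Omega$. Take $\Omega=2C_1+2$. The upper bound follows from the same estimates. From now on constants may depend on this $\Omega$.

\claim
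\begin{align}
|d\mathcal L/d\tau|\le C(\cP+\e L^2).\label{deriv}
\end{align}

Write $H_\tau(f(\tau))$ as an integral over the initial positions of the particles, and differentiate under the integral sign. This is justified because the velocity is bounded on the support, the flow preserves volume, and $\nabla G_\Lambda$ is locally integrable. By (\ref{frame}) and the skewness of $J$, the terms containing $dy/d\tau$ add up to zero. Only the explicit dependence of $H_\tau$ on $\tau$ remains. Since $\cF_{\partial_\tau K^X}=\partial_\tau\cF$,
\[
\frac{d\mathcal L}{d\tau}=\Xi_{\partial_\tau K^X}-\int\partial_\tau(\cF+\ell)\cdot\cM\,d\zeta-\frac12\int y\cdot(\partial_\tau B)y\,(f-f_*).
\]
Theorem \ref{coercive} and (\ref{small}) now give (\ref{deriv}).

\claim
\begin{align}
\cP(0)\le C(\beta_\e+\e L).\label{initial}
\end{align}

By Lemma \ref{approx}(ii), replacing $X_0$ by $X^\e(0)$ changes the integral in (\ref{beta}) by $O(\e^4)$. So at time zero $\cI-\Lambda/2\le\beta_\e+C\e$. Since $E(f-f_*)\ge0$ and $4\pi|w|\le\big||y|^2-1\big|$,
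\[
\cD\le\int|w||f-f_*|\le\frac1{4\pi}\int(|y|^2-1)(f-f_*)=\frac1{4\pi}\Big(\cI-\frac\Lambda2\Big).
\]
This proves (\ref{initial}).

\medskip
By (\ref{equiv})--(\ref{initial}) and Gronwall's inequality,
\begin{align}
\cP(\tau)\le C(\beta_\e+\e L^2)\label{final}
\end{align}
for as long as $\cP\le\sigma^6$ and $\tau\le T$. If $\beta_0$ and $\e_0$ are small, the right sides of (\ref{initial}) and (\ref{final}) are less than $\sigma^6/2$. By continuity, (\ref{final}) then holds on all of $[0,T]$.

In the original variables, the left side of (\ref{main2}) is at most $C\e^3\cI\le C\e\cP/L$. This proves (\ref{main2}), and (\ref{main1}) follows from it by Lemma \ref{approx}(ii). Finally, take $Z_\tau(z)=\e\sA(z)Y(z/\e)$, with $Y$ from Theorem \ref{column}. By (\ref{rb}), the left side of (\ref{main3}) equals $\e\int\|r_\zeta\|_1^2\,d\zeta\le C\e\cP$. This completes the proof of Theorem \ref{main}.

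\end{document}
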